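\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\MC}[1]{\mathcal{#1}}
\newcommand{\MF}[1]{\mathfrak{#1}}
\newcommand{\OP}[1]{\operatorname{#1}}
\newcommand{\PRIM}{\mathrm{prim}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmn}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Theta Series and the Inverse Period Map\\ for Polarized $K3$ Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
For every $g\geq 3$, we invert the period map of the full
$19$-dimensional family of polarized $K3$ surfaces of genus $g$.
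We define a graded ring of theta series by explicit functional equations
for an infinite dihedral group of birational maps, and we prove that it is
the homogeneous coordinate ring of the $K3$ surface with a prescribed period.
As for the Tate curve, the ring is defined over power series in the
exponential of one period coordinate.
This gives the Fourier--Jacobi expansion of every projective invariant of
the surface.
\end{abstract}

\section{Introduction}

A polarized $K3$ surface of genus $g$ is a $K3$ surface $X$ together with a
primitive ample class $l$ of square $2g-2$.
Smooth quartic surfaces are examples with $g=3$.
The Torelli theorem says that $(X,l)$ is determined by its period, a point of
a $19$-dimensional domain of type IV, but it does not tell us how to find
equations of $X$ from the period.
The purpose of this paper is to give such a construction for all $g\geq3$.

Our model is the elliptic curve $\C^\times/q^\Z$.
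Its ring of theta functions consists of the Laurent series with
$F(qu)=u^{-n}F(u)$, and $q$ is exactly the exponential of the period.
A Kummer surface is described in the same way, by theta functions of two
variables which have a given parity and vanish at some points of order two.
We show that a general polarized $K3$ surface also has a description of this
kind, provided that the transformations in the functional equations are
allowed to be birational.

Explicit inverse period maps are known for many special families.
Hashimoto \cite{Ha} inverted the period map of the $\MF{S}_5$-invariant pencil
of quartics by theta constants, and he pointed out the difficulty of finding
the corresponding automorphic forms in $19$ variables.
For other families of large Picard number, see \cite{CD,MT,Na}.
Recent work of Clingher, Malmendier and Williams \cite{CMW} and of
Sakai \cite{Sa} treats families of elliptic $K3$ surfaces.
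All these results start from a normal form for the equations, and express its
coefficients by automorphic forms.
For large $g$ there is no normal form with free coefficients, since the moduli
space is of general type \cite{GHS}.
We therefore construct the coordinate ring itself.

We first fix coordinates on the period domain.
Put $N=g+1$ and $\e(x)=\exp(2\pi ix)$, and set
\begin{equation}\label{defK}
\begin{gathered}
K_\C=\Bigl\{v=(a,b,m_1,\ldots,m_{16})\in\C^{18}\Bigm|
 \sum m_i=(3-g)(a+b)\Bigr\},\\
Q(v)=(g-1)(a^2+b^2)+\sum m_i^2 .
\end{gathered}
\end{equation}
In Section~\ref{S1} we define a lattice $K\subset K_\C$ such that
$\Lambda_g=U\oplus U\oplus K[-1]$ is the primitive cohomology lattice in genus
$g$. A component of the period domain consists of the lines spanned by
\begin{equation}\label{defZ}
Z(\tau,v,\sigma)=\bigl(1,\ \tau\sigma-\tfrac12Q(v);\ \tau,\ \sigma;\ v\bigr),
\end{equation}
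where $\OP{Im}\tau>0$ and $2\OP{Im}\tau\OP{Im}\sigma>Q(\OP{Im}v)$.
Let $E=\C/(\Z+\Z\tau)$, $h=(1+\tau)/2$ and
\[
\Sigma=\{z\in\C\mid 2z\in a+\Z(b-a)+\Z+\Z\tau\}.
\]
We call $(\tau,v)$ \emph{admissible} if $b-a$ has infinite order in $E$, the
points $2a,2b$ are nonzero in $E$, and the points $m_i+h$ are distinct in $E$
and do not lie in $\Sigma$.
A failure of these conditions is a rational linear relation among the periods.
So every period point of a surface of Picard number one is admissible.

Next we define the ring.
Let $\theta,\vartheta,\eta$ be the Jacobi and Dedekind functions in
(\ref{products}), and put
\begin{equation}\label{defG}
G(z)=\frac{\theta(z-m_1)\cdots\theta(z-m_{16})}
{\eta^{12}\,\vartheta(2z-a)^2\,\vartheta(2z-b)^2}.
\end{equation}
Let $\MC{M}$ be the field of meromorphic functions of $z\in\C$, and let
\[
\MC{N}=\MC{M}[u,u'][[q]]\big/\bigl(uu'-qG(z)\bigr).
\]
An element of $\MC{N}$ has a unique expression
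$F=f_0+\sum_{k\geq1}(f_ku^k+f_{-k}u'^k)$ with $f_k\in\MC{M}[[q]]$.
The ring $\MC{N}$ is contained both in $\MC{M}[u^{\pm1}][[q]]$ and in
$\MC{M}[u'^{\pm1}][[q]]$. These two rings carry the involutions
\[
r_+:(z,u)\mapsto(a-z,1/u),\qquad r_-:(z,u')\mapsto(b-z,1/u'),
\]
respectively.
For $n\geq0$, let $R_n$ be the set of $F\in\MC{N}$ with the following
properties.
\begin{itemize}
\item[(T1)] $F$ is invariant under $z\mapsto z+1$, and
\[
F\bigl(z+\tau,\ \e(-Na)u,\ \e(-Nb)u'\bigr)=\e\bigl(-nN(z+\tau/2)\bigr)F(z,u,u').
\]
\item[(T2)] $F=(-u)^n\,r_+F$ and $F=(-u')^n\,r_-F$.
\item[(T3)] The coefficients of the $f_k$ have no poles outside $\Sigma$.
\item[(T4)] For $j,k\in\Z$, each $q$-coefficient of
$F\in\MC{M}[u^{\pm1}][[q]]$ has order at least $n$ at the point
\[
(z,u)=\bigl((a+j+k\tau)/2,\ \e(-Nk(a+j)/2)\bigr).
\]
The same holds with $(b,u')$ in place of $(a,u)$.
\end{itemize}
Here the order of a meromorphic function of two variables at a point is the
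multiplicity of its numerator minus that of its denominator.
The sum $R=\bigoplus R_n$ is a graded $\C[[q]]$-algebra.
Our main result is as follows.

\begin{thmn}
Let $g\geq3$ and let $(\tau,v)$ be admissible.
\begin{itemize}
\item[(i)] $R\otimes_{\C[[q]]}\C((q))$ is the homogeneous coordinate ring
$\bigoplus H^0(X,L^n)$ of a polarized $K3$ surface $(X,L)$ of genus $g$ over
$\C((q))$.
\item[(ii)] The series $F_0,\ldots,F_g$ in (\ref{basis}) form a basis of $R_1$.
\item[(iii)] The period of $(X,L)$ is $Z(\tau,v,\sigma)$, where $q=\e(\sigma)$.
More precisely, the moduli point of $(X,L)$ is the germ at $q=0$ of the
holomorphic curve $\e(\sigma)\mapsto[Z(\tau,v,\sigma)]$ in the moduli space.
\end{itemize}
\end{thmn}

Thus the $19$ parameters in the definition of $R$ are the period coordinates
themselves, to all orders in $q$ and with no undetermined constant.
An absolute projective invariant, computed from $R$, is the Fourier--Jacobi
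expansion of the corresponding automorphic function.
This expansion converges for small $q\neq 0$, and the value at an arbitrary
$\sigma$ is obtained by meromorphic continuation in the single variable $q$.
We use the theta series themselves only as formal series, and we do not treat
$g=2$.

The construction is related to several earlier ones.
At $q=0$ we get a union of two rational normal scrolls, the degeneration used by
Ciliberto, Lopez and Miranda \cite{CLM}.
Koike and Uehara \cite{KU1,KU2} obtain $K3$ surfaces, including projective
ones, by gluing open parts of two rational surfaces along a neck, and they
compute periods on explicit cycles.
This is the closest work to ours, and we use similar cycles.
Their gluing map is supplied by Arnold's linearization theorem under a
Diophantine condition, whereas ours is given by closed formulas.
Near maximal degenerations, the scattering diagrams of Kontsevich--Soibelman and
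Gross--Siebert yield smoothings with theta functions and exact period
coordinates by an inductive procedure \cite{KS,GHSi,RS}.
The local condition (T4) is modeled on the description of rank one Coulomb
branches by affine blow-ups \cite{BFM,BFN}; see \cite{We} for the elliptic
case. The idea of viewing a $K3$ surface as a compact Coulomb branch comes from
physics \cite{In}.

The paper is organized in five further sections.
Section~\ref{S1} collects facts on lattices, theta functions and degenerations.
In Section~\ref{S2}, we smooth the union of two scrolls by explicit charts.
In Section~\ref{S3}, we identify its coordinate ring with $R$ and write down a
basis of $R_1$.
In Section~\ref{S4}, we show that the periods are linear in $\log q$ and
compute their leading terms.
In Section~\ref{S5}, we finish the proof and deduce the expansions of
automorphic forms.

\section{Some basic facts on lattices, theta functions and degenerations}
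\label{S1}

Let $K$ be the group generated by $K_0=K_\C\cap\Z^{18}$ and
\[
\kappa=\tfrac1N(2,2,1,\ldots,1)-(0,0,4,0,\ldots,0)\in K_\C .
\]

\begin{lem}\label{LEMlattice}
$(K,Q)$ is an even positive definite lattice of rank $17$ and discriminant
$2g-2$. Its dual $K^\vee$ consists of the linear forms
\[
n_aa+n_bb+\sum n_im_i,\qquad n_a,n_b,n_i\in\Z,\quad
2n_a+2n_b+\sum n_i\equiv0\bmod N.
\]
\end{lem}
\begin{proof}
Put $d=g-1$. The lattice $K_0$ is the kernel of the primitive linear form
$(d-2)(a+b)+\sum m_i$ on a lattice of discriminant $d^2$.
So its discriminant is $d^2\bigl(2(d-2)^2/d+16\bigr)=2dN^2$.
On $K_0$ we have $Q\equiv d(a+b)+\sum m_i\equiv0\bmod 2$.
The inner product of $\kappa$ with $v\in K_\C$ is $a+b-4m_1$, and in particular
$Q(\kappa)=16$. Since $\kappa$ has order $N$ modulo $K_0$, the first assertion
follows. An integral linear form on $K_0$ extends to $\Z^{18}$, and the
congruence says that it is integral on $\kappa$.
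\end{proof}

We give $\Lambda_g=\Z^4\oplus K$ the form
$\langle x,x\rangle=2x_3x_4-2x_1x_2-Q(v)$, where $x=(x_1,x_2;x_3,x_4;v)$. Then
\[
\langle Z,Z\rangle=0,\qquad
\langle Z,\bar Z\rangle=4\OP{Im}\tau\OP{Im}\sigma-2Q(\OP{Im}v).
\]
By a \emph{marking} of $(X,l)$ we mean an isometry
$\alpha:H^2_\PRIM(X,\Z)\to\Lambda_g$ which turns the linear form $a-m_1-m_2$
into evaluation on an integral homology class of degree one.
Markings exist by Proposition~\ref{PROPlimit} and the connectedness of the
moduli space.
Two markings differ by an element of the group $\widetilde{\OP{O}}(\Lambda_g)$ of
isometries acting trivially on the discriminant group.
So the quotient $\MC{F}_g$ of the period domain by this group is the usual
moduli space of quasi-polarized $K3$ surfaces.
The curve $\e(\sigma)\mapsto[Z(\tau,v,\sigma)]$ extends over $q=0$ in the
Baily--Borel compactification, and so it defines a $\C((q))$-point of
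$\MC{F}_g$. This point is the germ in the main theorem.

Writing $p^c=\e(c\tau)$, we put
\begin{equation}\label{products}
\begin{aligned}
\theta(z)&=\prod_{n\geq1}(1-p^n)\bigl(1+p^{n-1/2}\e(z)\bigr)
 \bigl(1+p^{n-1/2}\e(-z)\bigr),\\
\vartheta(z)&=-p^{1/8}\e(-z/2)\prod_{n\geq1}(1-p^n)
 \bigl(1-p^{n-1}\e(z)\bigr)\bigl(1-p^n\e(-z)\bigr),\\
\eta&=p^{1/24}\prod_{n\geq1}(1-p^n).
\end{aligned}
\end{equation}
On $E$, the functions $\theta$ and $\vartheta$ have a single simple zero, at $h$
and at $0$ respectively. Their quasi-periodicity and (\ref{defK}) give
\[
G(z+1)=G(z),\qquad G(z+\tau)=\e\bigl(-N(a+b)\bigr)G(z).
\]
Hence the substitutions in (T1) preserve the equation $uu'=qG(z)$.
Under $(\tau,z)\mapsto(-1/\tau,z/\tau)$, the functions $\theta,\vartheta,\eta$
are multiplied by
\begin{equation}\label{modular}
\sqrt{-i\tau}\,\e(z^2/2\tau),\qquad -i\sqrt{-i\tau}\,\e(z^2/2\tau),\qquad
\sqrt{-i\tau}.
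\end{equation}

We shall use the following description of limit periods.

\begin{thm}[{\cite[\S3]{Fr}}]\label{THMfriedman}
Let $\{Y_q\}$ be a semistable degeneration of $K3$ surfaces over a disc, with a
generator $\omega$ of the relative dualizing sheaf.
Assume that $Y_0=Y^+\cup Y^-$ consists of two rational surfaces meeting along
$C\cong E$, and that $\omega$ has residue $\pm dz/2\pi i$ along $C$.
Then the tubes over the $1$-cycles of $C$ form a primitive isotropic sublattice
$J\subset H_2(Y_q,\Z)$ of rank two, and
\[
J^\perp/J\cong\{(\xi_+,\xi_-)\in\OP{Pic}Y^+\oplus\OP{Pic}Y^-\mid
\xi_+\cdot C=\xi_-\cdot C\}\big/\Z(C,-C),
\]
compatibly with degrees for line bundles on the family.
As $q\to0$, the period of a class in $J^\perp$ tends, modulo $\Z+\Z\tau$ and up
to a fixed sign, to $\xi_+|_C-\xi_-|_C\in\OP{Pic}^0(C)=E$.
\end{thm}

\section{A smoothing of the union of two scrolls}\label{S2}

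From now on $(\tau,v)$ is admissible.
In this section, we construct a projective family over $\C[[q]]$.
The main point is a change of charts along eight infinite chains of lines.

\subsection{The scrolls}

Let $V$ be the $N$-dimensional space of entire functions with
\[
f(z+1)=f(z),\qquad f(z+\tau)=\e\bigl(-N(z+\tau/2)\bigr)f(z).
\]
It contains $\theta^N$.
Evaluation at $z$ is a vector $P(z)\in V^*$, and $z\mapsto[P(z)]$ embeds $E$ in
$\P^g$. Let $\varpi:E\to\P^1$ be the quotient by $z\mapsto a-z$.
Let $S^+\to\P^1$ be the ruled surface whose fibers are the lines spanned by the
fibers of $\varpi$. It contains $E$ as a bisection $C$.
We denote by $H$ the pull-back of $\MC{O}_{\P^g}(1)$.
The group $\OP{Pic}S^+$ is generated by $H$ and a ruling, and $H^2=g-1$.
Moreover, $H$ is ample. Indeed, $S^+$ is the projectivization of
$\varpi_*\MC{O}_E(1)$, and this bundle is ample because
$H^1(E,\MC{O}_E(1)\otimes\varpi^*\MC{O}(-2))=0$. For $g=3$, this vanishing uses
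$2a\neq0$.

We parametrize $S^+$ by the vectors
\begin{equation}\label{frame}
P(z)-uP(a-z).
\end{equation}
Where $2z\neq a$ in $E$, the pair $(z,u)$ is a system of local coordinates in
which $C=\{u=0\}$, and (\ref{frame}) is a frame of $H^{-1}$.
Evaluation on this frame identifies the meromorphic sections of $H^n$ with the
functions in $\MC{M}(u)$ satisfying (T1) and $F=(-u)^nr_+F$.

Now let $2z_0=a+j+k\tau$ and $\zeta=z-z_0$.
We have $P(a-z)=\mu(\zeta)P(z_0-\zeta)$, where
$\mu(\zeta)=\e\bigl(Nk((a+j)/2-\zeta)\bigr)$. Put
\begin{equation}\label{xy}
w=\mu(\zeta)u,\qquad x=\zeta\,\frac{1+w}{1-w},\qquad
y=x^2-\zeta^2=\frac{4\zeta^2w}{(1-w)^2}.
\end{equation}
If $P(z_0+\zeta)=P_0(\zeta^2)+\zeta P_1(\zeta^2)$, then (\ref{frame}) equals
$(1-w)(P_0+xP_1)$. So $(x,y)$ are coordinates on $S^+$ at the point $z_0\in C$.
Here $C=\{y=0\}$, the ruling through this point is the tangent line
$\{y=x^2\}$, and the function $1-w$ represents a local generator of $H$.

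The point in (T4) is $(\zeta,w)=(0,1)$, and $(\zeta,x)$ is a chart on its
blow-up. Therefore \emph{a meromorphic section of $H^n$ has no pole along the
tangent line if and only if it has order at least $n$ at this point}.

Finally, $d\zeta\wedge dw/w=dx\wedge dy/y$. Hence
\begin{equation}\label{omega}
\omega=\frac1{2\pi i}\,dz\wedge\frac{du}{u}
\end{equation}
is a $2$-form on $S^+$ with divisor $-C$.

We define $S^-$ in the same way from $(b,u')$.
Let $X_0$ be the normal crossing surface obtained by gluing $S^+$ and $S^-$
along $C$. The two bundles $H$ glue to an ample line bundle $L_0$.
Consider the exact sequence
\[
0\to H^n(-C)|_{S^+}\to L_0^n\to H^n|_{S^-}\to0 .
\]
The outer terms have no $H^1$, by Kodaira vanishing and the rationality of
$S^+$, and by the ampleness of the vector bundle defining $S^-$. Thus
\begin{equation}\label{vanishing}
H^1(X_0,L_0^n)=0\qquad(n\geq0).
\end{equation}

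\subsection{Construction of the family}

We construct compatible flat analytic deformations $X_k$ of $X_0$ over
$\C[q]/(q^{k+1})$. They all have the underlying topological space of $X_0$.

\medskip\noindent\emph{Step 1: the neck.}
Remove from $X_0$ the eight points of $C$ with $2z=a$ or $2z=b$.
On $S^\pm\smallsetminus C$ take the trivial deformation.
Near a remaining point of $C$ take the hypersurface $uu'=qG(z)$.
Where $u\neq0$ it has coordinates $(z,u)$ over the base, and we glue it to
$S^+\smallsetminus C$ by them. We glue it to $S^-\smallsetminus C$ by $(z,u')$.
This defines a deformation $\MF{Y}$ of the complement of the eight points.
It carries a line bundle which is $H$ on $S^\pm\smallsetminus C$ and is
trivialized on each hypersurface chart, the gluing being given by (\ref{frame})
and (T1). The form (\ref{omega}) equals $-dz\wedge du'/(2\pi iu')$, and it
generates the relative dualizing sheaf of $\MF{Y}$.

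\medskip\noindent\emph{Step 2: the chains.}
Take $z_0$ with $2z_0=a$ in $E$. The case $2z_0=b$ is symmetric. Put
\[
z_1=b-z_0,\quad z_2=a-z_1,\quad z_3=b-z_2,\ \ldots
\]
Since $b-a$ has infinite order, these points are distinct in $E$, and the eight
sequences form a partition of the image of $\Sigma$.
Let $\ell_0\subset S^+$ be the tangent line at $z_0$.
For $j\geq1$, let $\ell_j$ be the ruling joining $z_{j-1}$ and $z_j$.
It lies in $S^-$ for odd $j$ and in $S^+$ for even $j$.
Accordingly, we put $(t_j,t_j',r_j)=(u',u,r_-)$ for odd $j$ and
$(u,u',r_+)$ for even $j$.

We regard $r_\pm$ as automorphisms of the field $\MC{M}(q,u)$, where $u'=qG/u$.
Let $\zeta_j,w_j,x_j,y_j$ be the images of $\zeta,w,x,y$ under
$r_j\circ\cdots\circ r_1$. Then $\zeta_j=(-1)^j(z-z_j)$.
By admissibility, $G$ has a double pole at $z_0$ and is a unit at $z_j$ for
$j\geq1$. Since $r_-u=qG(b-z)u'$ and $r_+u'=qG(a-z)u$, induction gives
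\begin{equation}\label{wj}
w_j\doteq q^jt_j\zeta_j^{-2},\qquad
q^{-j}y_j\doteq\frac{t_j}{(1-w_j)^2}\qquad(j\geq1),
\end{equation}
and $q^{j+1}/y_j\doteq t_j'(1-w_j)^2$ for $j\geq0$.
Here $\doteq$ means equality up to a function of $z$ which is a unit at $z_j$.

We now prescribe the following charts.
\begin{itemize}
\item[(a)] At $z_j\in C$ $(j\geq0)$, we take the hypersurface $ss'=q$ with
coordinates
\[
x_j,\qquad s=q^{-j}y_j,\qquad s'=q^{j+1}/y_j .
\]
\item[(b)] Along $\ell_j\smallsetminus C$ $(j\geq1)$, we take the coordinates
$x_j,\ q^{-j}y_j$.
\end{itemize}
Along $\ell_0\smallsetminus C$ we keep the trivial deformation of $S^+$.

Let us check that these charts glue.
The listed functions are regular on $\MF{Y}$ near the locus in question, away
from the chain. Modulo $q$, they extend to coordinates of $X_0$.
For $j\geq1$ this follows from (\ref{wj}).
For $j=0$ they reduce to $(x,y,0)$ on $S^+$ and, up to a unit in the last entry,
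to $(\zeta,0,u')$ on $S^-$.
By flatness, they therefore identify $\MF{Y}$ with the new chart away from the
chain. The charts at the two ends of $\ell_j$ agree with (b), because
$(x_{j-1},y_{j-1})$ and $(x_j,y_j)$ are the same functions on the scroll,
written in two coordinate systems related by $r_j$.

If $j>k$, then $w_j\equiv0\bmod q^{k+1}$, and the charts of index $j$ are already
charts of $\MF{Y}$ modulo $q^{k+1}$.
So at each order only finitely many lines are modified, and we obtain $X_k$.

\medskip\noindent\emph{Step 3: the line bundle and the $2$-form.}
We extend the line bundle by taking as a generator on the charts of index $j$
the function $\varepsilon_j$ defined by
\begin{equation}\label{eps}
\varepsilon_0=1-w,\qquad
\varepsilon_j=-t_j\,(r_j\varepsilon_{j-1})\,q^j/y_j .
\end{equation}
The transition function along $\ell_j$ is the unit $q^j/y_j$.
By (\ref{wj}) we have $\varepsilon_j\doteq(1-w_j)^{2j+1}$.
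Hence the extension reduces to $L_0$ modulo $q$, and for $j>k$ it changes
nothing modulo $q^{k+1}$.
Since $r_\pm$ preserve $\omega$, we have $2\pi i\,\omega=dx_j\wedge dy_j/y_j$.
So $\omega$ generates the relative dualizing sheaf on the new charts as well.

\begin{prop}\label{PROPfamily}
The $X_k$ are the reductions of a flat projective scheme $\MC{X}$ over $\C[[q]]$
with an ample line bundle $\MC{L}$.
The generic fiber $(X,L)$ is a $K3$ surface with $L^2=2g-2$, and $\omega$ is a
nowhere vanishing $2$-form on it.
\end{prop}
\begin{proof}
Since $L_0$ is ample, GAGA and Grothendieck's existence theorem apply.
The charts show that the generic fiber is smooth.
It has trivial canonical bundle, and $H^1(X,\MC{O}_X)=0$ by (\ref{vanishing}).
\end{proof}

The total space $\MC{X}$ has sixteen nodes, at the zeros of $G$.
Blowing up $S^+$ gives a semistable model $\widetilde{\MC{X}}$, in which $S^+$
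is replaced by its blow-up at the points $m_i+h$.

\section{Theta series}\label{S3}

In this section, we determine the sections of $\MC{L}^n$.

\subsection{The homogeneous coordinate ring}

\begin{prop}\label{PROPring}
$H^0(\MC{X},\MC{L}^n)=R_n$ for all $n\geq0$.
\end{prop}
\begin{proof}
Take a section of $\MC{L}^n$ and reduce it modulo $q^{k+1}$.
On $S^+$, away from $C$ and the modified lines, it has the form
$\sum q^iF_{(i)}(z,u)$.
Regularity on the neck shows that $F_{(i)}$ has a pole of order at most $i$ at
$u=0$. By the symmetry $r_+$, it is a Laurent polynomial in $u$.
The same holds on $S^-$.
The coefficients are meromorphic at the points of $\Sigma$, because
$x_j,y_j,\varepsilon_j$ have poles of finite order there modulo $q^{k+1}$.
So the section gives an element of $\MC{N}$, which determines it.
The conditions (T1) and (T2) express the gluing, (T3) follows from regularity on
the neck, and (T4) from regularity along the tangent lines.
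This proves $H^0(\MC{X},\MC{L}^n)\subset R_n$.

Conversely, let $F\in R_n$, and let $\nu(k)$ be the $q$-adic order of the
coefficient of $u^k$ in $F\in\MC{M}[u^{\pm1}][[q]]$.
The two equations (T2) give
\begin{equation}\label{growth}
\nu(n-k)=\nu(k),\qquad \nu(-n-k)=\nu(k)+2k+n .
\end{equation}
If $n=0$, it follows that $F$ is independent of $u$.
Its coefficients are elliptic functions with the further period $b-a$, so they
are constant.

Let $n\geq1$. We claim that $F\bmod q$ is a regular section of $L_0^n$.
Its restrictions to $S^\pm$ are meromorphic sections of $H^n$.
They are regular at the generic point of $C$ and agree there.
By (T3) and (T4), it remains to exclude a pole along $\ell_j$ for $j\geq1$.

By (\ref{growth}) we have $\nu(k+2n)=\nu(k)+2k+n$, so $\nu$ grows quadratically.
Hence $F=\sum q^iF_{(i)}$, where the exponents of $u$ in $F_{(i)}$ have absolute
value at most $D_i=O(\sqrt i\,)$.
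Any word in $r_\pm$ sends $u$ to $u^{\pm1}$ times a power of $q$ and a function
of $z$. So such a word can be applied to $F$ term by term, and the equations
(T2) can be iterated.

Near $z_0\in S^+$, the section $F_{(i)}$ has poles only along $C$. Thus
\[
F_{(i)}=(1-w)^n\Phi_i(x,y),\qquad \Phi_i\in y^{-D_i}\C[[x,y]].
\]
Apply $r_j\circ\cdots\circ r_1$, and use (T2) and (\ref{eps}).
With $s=q^{-j}y_j$, we obtain
\[
F=\bigl(q^{j(j-1)/2}s^j\varepsilon_j\bigr)^n\sum_iq^i\Phi_i(x_j,q^js)
\quad\text{in }\ \C((\zeta_j))[t_j^{\pm1}]((q)).
\]
Since $i-jD_i\to\infty$, this shows that
$F/\varepsilon_j^n\in\C[[x_j]][s^{\pm1}]((q))$.
Modulo $q$ we have $x_j=\zeta_j$, $s\doteq t_j$ and $\varepsilon_j\doteq1$.
Therefore the lowest term of $F$ with respect to $q$ lies in
$\C[[\zeta_j]][t_j^{\pm1}]$. The claim follows.

By (\ref{vanishing}), the section $F\bmod q$ lifts to a section of $\MC{L}^n$.
The difference of $F$ and this lift lies in $R_n\cap q\MC{N}=qR_n$.
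Repeating the argument and using the $q$-adic completeness of
$H^0(\MC{X},\MC{L}^n)$, we find that $F$ is a section.
\end{proof}

\subsection{A basis in degree one}

For a variable $z$, let $z^+_1,z^+_2,\ldots$ be the sequence
$a-z,\ b-z_1^+,\ a-z_2^+,\ldots$. Define $z_j^-$ by interchanging $a$ and $b$.
For $f\in\MC{M}[[q]]$, put
\begin{equation}\label{bracket}
\begin{split}
[f]=f(z)+\sum_{j\geq1}(-1)^jq^{j(j-1)/2}
\Bigl(&u^jf(z_j^+)\prod_{i=1}^{j-1}G(z_i^+)^{j-i}\\
&+u'^jf(z_j^-)\prod_{i=1}^{j-1}G(z_i^-)^{j-i}\Bigr).
\end{split}
\end{equation}
This is the sum of the translates of $f$ under the infinite dihedral group
generated by $-u\,r_+$ and $-u'r_-$.
The group permutes the exponents of $u$ simply transitively.
So every element of $R_1$ equals $[f]$, where $f$ is its coefficient of $u^0$.

To determine $f$, we use the Appell sum
\[
A(z,c)=2\pi i\sum_{n\in\Z}\frac{\e(Nn^2\tau/2+Nnz)}{\e(z+n\tau-c)-1}.
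\]
As a function of $z$, it has the quasi-periodicity of $V$, and its only pole on
$E$ is a simple pole of residue $1$ at $c$.
For each of the eight chains, put
\[
B_j(\zeta)=(-\mu(\zeta))^j\prod_{i=0}^{j-1}G\bigl(z_i+(-1)^i\zeta\bigr)^{j-i},
\qquad
\psi_j(\zeta)=B_j(\zeta)\,f\bigl(z_j+(-1)^j\zeta\bigr).
\]
The function $B_j$ has a pole of order exactly $2j$ at $\zeta=0$.
For $0\leq k<j$, define a germ $\varphi_{jk}$ at $z_k$ by
\[
\varphi_{jk}\bigl(z_k+(-1)^k\zeta\bigr)=
-\binom{j+k}{2k}\frac{(j+k+1)\psi_j(\zeta)+(j-k)\psi_j(-\zeta)}
{(2k+1)B_k(\zeta)},
\]
and define a linear operator $T$ by
\begin{equation}\label{defT}
(Tf)(z)=\sum_{\text{chains}}\ \sum_{0\leq k<j}q^{(j-k)(j+k+1)/2}
\mathop{\OP{Res}}_{c=z_k}A(z,c)\,\varphi_{jk}(c)\,dc .
\end{equation}
This operator raises the $q$-adic order.

\begin{prop}\label{PROPbasis}
Let $\theta_r(z)=\sum_{n\equiv r\bmod N}\e(n^2\tau/2N+nz)$. Then
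\begin{equation}\label{basis}
F_r=[\,\theta_r+T\theta_r+T^2\theta_r+\cdots],\qquad r=0,\ldots,g,
\end{equation}
is a basis of $R_1$ over $\C[[q]]$.
\end{prop}
\begin{proof}
Let $F=[f]\in R_1$. Near $z_0$, the quotient $F/(1-w)$ is invariant under
$(\zeta,w)\mapsto(-\zeta,1/w)$. So (\ref{bracket}) reads
\[
F=\sum_{j\geq0}q^{j(j+1)/2}\bigl(\psi_j(\zeta)w^{-j}-\psi_j(-\zeta)w^{j+1}\bigr).
\]
With $\rho=(1-w)^2/w$, we have the Chebyshev identities
\begin{align*}
w^{-j}-w^{j+1}&=(1-w)\sum_k\frac{2j+1}{2k+1}\binom{j+k}{2k}\rho^k,\\
w^{-j}+w^{j+1}&=(1+w)\sum_k\binom{j+k}{2k}\rho^k .
\end{align*}
They express $F$ as a combination of the $(1-w)\rho^k$ with coefficients even in
$\zeta$, and of the $(1+w)\rho^k$ with coefficients odd in $\zeta$.
These Laurent polynomials vanish to distinct orders at $w=1$.
Hence (T4) says that both coefficients of index $k$ are $O(\zeta^{-2k})$.
Their sum is
\[
q^{k(k+1)/2}B_k(\zeta)\Bigl(f-\sum_{j>k}q^{(j-k)(j+k+1)/2}\varphi_{jk}\Bigr)
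\bigl(z_k+(-1)^k\zeta\bigr).
\]
It follows that $f$ and $Tf$ have the same principal part at every point of
$\Sigma$. So $F\mapsto f-Tf$ is a map $R_1\to V[[q]]$.
By Proposition~\ref{PROPring} and (\ref{vanishing}), its reduction modulo $q$ is
the restriction $H^0(X_0,L_0)\to V$.
This is an isomorphism, since $H^0(S^\pm,H)=V$.
Therefore the map itself is an isomorphism, and $F_r$ is the inverse image of
$\theta_r$.
\end{proof}

\section{The periods of the family}\label{S4}

In this section, we first find a differential equation for $\omega$.
We then compute its initial values on convergent approximations of $\MC{X}$.

\subsection{A differential equation}

Let $\nabla$ be the Gauss--Manin connection on $H^2_{\mathrm{dR}}(X/\C((q)))$ in
the direction $q\,d/dq$.

\begin{prop}\label{PROPode}
$\nabla^2\omega=0$.
\end{prop}
\begin{proof}
We use the relative logarithmic de Rham complex of $\widetilde{\MC{X}}$.
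By the theorem on formal functions and GAGA, it suffices to work analytically
modulo $q^k$, for every $k$.
The logarithmic structure modulo $q^k$ can be read off from the charts of $X_k$.
Indeed, two local equations of a component of the special fiber differ by a
unit, which is unique modulo $q^k$.

Choose logarithmic vector fields $\xi_i$ lifting $q\,d/dq$ on the members of an
open cover. On \v Cech cochains, $\nabla$ is given by the formula of Katz and
Oda \cite{KO}:
\[
(\nabla c)_{i_0\cdots i_p}=\OP{Lie}_{\xi_{i_0}}c_{i_0\cdots i_p}
\pm\iota_{\xi_{i_0}-\xi_{i_1}}c_{i_1\cdots i_p}.
\]
Let $\xi_+$ be the lift which kills $z,u$, and $\xi_-$ the lift which kills
$z,u'$. Their difference is
$D=\xi_--\xi_+=u\partial_u-u'\partial_{u'}$.
Both are logarithmic on the neck, and they lift to the blow-up at the nodes.
The involution $r_\pm$ fixes $\xi_\pm$ and sends $D$ to $-D$.
So every translate of $\xi_\pm$ by a word in $r_\pm$ lies in $\xi_++\Z D$.

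We use $\xi_\pm$ on $S^\pm\smallsetminus C$ away from the modified lines, and
$\xi_+$ on the neck.
On the charts (a) and (b) we use the translate which kills $x_j$ and $y_j$.
It is logarithmic there, and it agrees with the fields chosen on the neighboring
charts of the chain, including that along $\ell_0$.
Thus each difference $\xi_i-\xi_{i'}$ is either zero, or locally a constant
multiple of $D$ on an open set where $z$ is a regular function.

All the $\xi_i$ preserve $\omega$.
Hence $\nabla\omega$ is represented by a $1$-cocycle whose entries are locally
constant multiples of $dz$.
Since $\OP{Lie}_{\xi_i}dz=0$ and $\iota_Ddz=0$, a second application of the
formula gives zero.
\end{proof}

\subsection{The limit periods}

For large $m$, embed $\MC{X}$ in a product of two projective spaces by
$\MC{L}^m$ and $\MC{L}^{m+1}$. This gives a formal arc in a Hilbert scheme.
Its generic point lies in the open set $\MC{H}$ of smooth $K3$ surfaces embedded
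in this way.
By Artin's approximation theorem \cite{Ar}, there are convergent arcs which
agree with it to any given order.
They give families $\{Y_q\}$ over small discs, which we call
\emph{approximations}.
We always take the order to be large, and we extend $\omega$ to a generator of
the relative dualizing sheaf to the same order.
After blowing up $S^+$, Theorem~\ref{THMfriedman} applies to $\{Y_q\}$.

Let $\ell_\pm$ be the classes of the rulings, and $E_1,\ldots,E_{16}$ the
exceptional curves. The element
\begin{equation}\label{degreeone}
(\ell_+-E_1-E_2,\,0)\in J^\perp/J
\end{equation}
has degree one. So the polarization of $Y_q$ is primitive.
Since divisibility is locally constant on $\MC{H}$, the class of $L$ is
primitive too.

We call $(\tau,v)$ \emph{generic} if $\tau,a,b,m_1,\ldots,m_{15}$ are
algebraically independent over $\Q$.

\begin{prop}\label{PROPlimit}
Let $(\tau,v)$ be generic, and let $\{Y_q\}$ be an approximation.
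There is a locally constant marking $\alpha$ of $Y_{\e(\sigma)}$ such that
\[
\pm\alpha(\omega)=Z(\tau,v,\sigma)+o(1)
\]
as $\OP{Im}\sigma\to\infty$ with $\OP{Re}\sigma$ bounded.
\end{prop}
\begin{proof}
We compute the periods of a set of generators of $H_2(Y_q,\Z)$.

\medskip\noindent\emph{The classes in $J^\perp$.}
The limit periods of $J$ form $\Z+\Z\tau$.
The restrictions of $\ell_+,\ell_-,E_i,H$ to $C$ have degrees $2,2,1,N$ and sums
$a,b,m_i+h,Nh$. In a combination of degree zero, the total coefficient of $h$ is
even. By Theorem~\ref{THMfriedman} and Lemma~\ref{LEMlattice}, the limit periods
of $J^\perp$ form the group
\[
\Pi=\Z+\Z\tau+K^\vee(v).
\]

\medskip\noindent\emph{A cycle through the neck.}
Identify $\C/\Z$ with $\C^\times$ by $s=\e(z)$.
Choose a simple loop $\MF{c}$ around $s=0$ which avoids the zeros and poles of
$G$, and which encloses exactly the following ones:
\begin{gather*}
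(a+j+k\tau)/2,\quad (b+j+k\tau)/2\qquad(k\geq1),\\
m_i+h+k\tau\qquad(k\geq1\text{ if }i\leq4,\quad k\geq0\text{ if }i\geq5).
\end{gather*}
Such a loop exists, because the zeros and poles are distinct and a circle meets
the requirement for all but finitely many of them.

By (\ref{products}), $G$ is $p^{-1}\e(4z-a-b)$ times a product of factors
$(1-cs^r)^{\pm1}$ with $r\neq0$. The factors $1-p^n$ cancel against $\eta^{12}$.
For $i\leq4$ we rewrite
\[
1+p^{1/2}\e(m_i-z)=p^{1/2}\e(m_i-z)\bigl(1+p^{-1/2}\e(z-m_i)\bigr).
\]
Now $G$ is the constant $\e(\tau+m_1+\cdots+m_4-a-b)$ times a product of such
factors, and each factor is a unit on the side of $\MF{c}$ where $s^r$ vanishes.
Each factor thus has a logarithm on that side, which vanishes at $s=0$ or
$s=\infty$. By Cauchy's theorem, its integral against $dz$ is zero.
So $\log G$ is single-valued on $\MF{c}$, and
\begin{equation}\label{integral}
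\frac1{2\pi i}\int_{\MF{c}}\log\bigl(qG(z)\bigr)\,dz
\equiv\sigma+\tau+m_1+\cdots+m_4-a-b\pmod\Z .
\end{equation}

The loop $\{z\in\MF{c},\,u=1\}$ bounds a chain in $S^+\smallsetminus C$ on which
$\omega$ vanishes. To see this, note that the curve $u=1$ factors through the
coordinate $s+\e(a)/s\in\C$. It can meet $C$ only at the points
$z=(a+j+k\tau)/2$ with $k\neq0$, since for $k=0$ it passes through $x=\infty$.
The points with indices $k$ and $-k$ have the same image in $\C$, and $\MF{c}$
encloses exactly one of them. The identity
\[
s+\e(a)/s-s_0-\e(a)/s_0=(s-s_0)(s-\e(a)/s_0)/s
\]
then shows that the image of $\MF{c}$ has winding number zero around each of
these images. This gives the chain. The same argument applies to $S^-$.

Fix a small $\epsilon>0$. Attach to the two chains the cylinders
$\{z\in\MF{c},\ \epsilon\leq u\leq1\}$ and
$\{z\in\MF{c},\ \epsilon\leq u'\leq1\}$.
The resulting chains are compact in the smooth locus of $Y_0$, so they deform to
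$Y_q$ with convergent integrals.
On a Stein neighborhood of $\MF{c}$ (taken in the covering $\C/\Z$ of $C$), we
lift $z,u,u'$ from $X_1$ to the family. We then have
\[
uu'=qG(z)+O(q^2),\qquad \omega=\bigl(1+O(q)\bigr)\,dz\wedge du/(2\pi iu).
\]
As $\log G$ is single-valued, we can join $u=\epsilon$ to $u'=\epsilon$ by a
cylinder over $\MF{c}$. This produces a cycle $\gamma$.
Up to sign and $o(1)$, its period is (\ref{integral}), which is congruent to
$\sigma$ modulo $\Pi$.

\medskip\noindent\emph{A second cycle through the neck.}
Put $\tau^*=-1/\tau$, $z^*=z/\tau$, $v^*=v/\tau$.
Multiplication by $\e(Nz^2/2\tau)$ identifies the spaces $V$ for $\tau$ and
$\tau^*$. The coordinates on the scrolls are then related by
\[
u^*=\e\bigl(N(2az-a^2)/2\tau\bigr)u,\qquad
u'^*=\e\bigl(N(2bz-b^2)/2\tau\bigr)u' .
\]
By (\ref{modular}),
\[
G^*(z^*)=\e\Bigl(\frac{\sum(z-m_i)^2-2(2z-a)^2-2(2z-b)^2}{2\tau}\Bigr)G(z).
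\]
Using (\ref{defK}), we find that $uu'=qG$ becomes $u^*u'^*=\e(\sigma^*)G^*$,
where $\sigma^*=\sigma-Q(v)/2\tau$. Also $\omega=\tau\omega^*$.
The previous construction, in the new coordinates, gives a cycle $\delta$.
Up to sign and $o(1)$, its period is congruent to
$\tau\sigma^*=\tau\sigma-Q(v)/2$ modulo $\Pi$.

\medskip\noindent\emph{The marking.}
The cycles $\gamma$ and $\delta$ cross the neck over a basis of $H_1(C,\Z)$.
So they pair unimodularly with $J$, and together with $J^\perp$ they generate
$H_2(Y_q,\Z)$.
We have shown that the asymptotic periods of $H_2(Y_q,\Z)$ form exactly the group
\[
\Pi+\Z\sigma+\Z\bigl(\tau\sigma-Q(v)/2\bigr)=\Lambda_g^\vee(Z).
\]
As $(\tau,v)$ is generic, this group of functions of $\sigma$ is isomorphic to
$\Lambda_g^\vee$. We get a surjection $H_2(Y_q,\Z)\to\Lambda_g^\vee$ which kills
the polarization. By comparison of ranks, it is dual to an isomorphism of groups
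$\alpha:H^2_\PRIM(Y_q,\Z)\to\Lambda_g$ with $\alpha(\omega)=Z+o(1)$.

The periods are polynomials in $\sigma$ with coefficients meromorphic in $q$, so
the error is exponentially small.
Since $\omega$ is isotropic, the cup product transported by $\alpha$ vanishes on
$Z(\tau,v,\sigma)$ for all $\sigma$.
For suitable $\sigma$, this is a generic point over $\Q$ of the quadric of
$\Lambda_g$. Hence the two forms are proportional.
Both have signature $(2,19)$ and discriminant of absolute value $2g-2$, so
$\alpha$ is an isometry.
Finally, the class (\ref{degreeone}) has limit period $\pm(a-m_1-m_2)$ modulo
$\Z+\Z\tau$. Therefore $\alpha$ or $-\alpha$ is a marking.
\end{proof}

\section{The inverse period map and automorphic forms}\label{S5}

Parts (i) and (ii) of the main theorem follow from
Propositions~\ref{PROPfamily}, \ref{PROPring} and \ref{PROPbasis}, together with
the primitivity of $L$. We now prove part (iii).

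\begin{thm}\label{THMmain}
For admissible $(\tau,v)$, the moduli point of $(X,L)$ is the germ of the curve
$q=\e(\sigma)\mapsto[Z(\tau,v,\sigma)]$.
If $(\tau,v)$ is generic, the period vector of $\omega$ is
$\pm Z(\tau,v,\sigma)$.
\end{thm}
\begin{proof}
First let $(\tau,v)$ be generic.
Choose a neat normal subgroup of finite index in
$\widetilde{\OP{O}}(\Lambda_g)$, and let $M$ be the corresponding quotient of
the period domain.
Let $\overline M$ be a smooth projective toroidal compactification \cite{AMRT}.
For some $r\geq1$, the functions $(\tau,v,\e(\sigma/r))$ are local coordinates
along one of its boundary divisors.
A finite \'etale cover of the primitively polarized part of $\MC{H}$ has an
algebraic period map to $M$.

After adjoining a root $q_1$ of $q$, the point defined by $X$ lifts to this
cover. By Hensel's lemma, sufficiently close approximations lift to points which
converge to it $q$-adically.
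Their images in $\overline M$ eventually have the same center and the same
leading terms as the image of $X$.
By Proposition~\ref{PROPlimit}, for a suitable choice of the lift, the formal
period coordinates of $X$ satisfy
\[
\tilde\tau=\tau+O(q_1),\qquad \tilde v=v+O(q_1),\qquad
\tilde\sigma=\sigma+O(q_1),
\]
where $\sigma$ stands for $(\log q)/2\pi i$.

The Gauss--Manin connection is regular singular.
So the primitive de Rham cohomology of $X$ is the pull-back of the canonical
extension of the flat bundle on $M$ \cite{De}, and $Z$ generates the Hodge line
of this extension. Thus
$\omega=\lambda Z(\tilde\tau,\tilde v,\tilde\sigma)$, where
$\lambda=\pm1+O(q_1)$, again by Proposition~\ref{PROPlimit}.
By Proposition~\ref{PROPode}, every coordinate of this vector lies in
$\C+\C\sigma$.
The coordinates $\lambda,\lambda\tilde\tau,\lambda\tilde v$ contain no
logarithm, so they are constant.
The coordinate $\lambda\tilde\sigma$ then gives $\tilde\sigma=\sigma$.
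This proves the theorem for generic $(\tau,v)$.

Now let $(\tau_0,v_0)$ be any admissible point.
Embed $\MC{F}_g$ in a projective space by automorphic forms.
Their values at $Z$ are holomorphic in $(\tau,v,q)$ near $q=0$.
Let $\Psi$ be one of the bihomogeneous equations of the closure of the graph of
the moduli map on the primitively polarized part of $\MC{H}$.

The construction of $X_k$ requires only finitely many open conditions, and it is
holomorphic in $(\tau,v)$.
By (\ref{vanishing}), bases of sections at $(\tau_0,v_0)$ extend to a
neighborhood, so the Hilbert point of $X_k$ is holomorphic there.
Evaluate $\Psi$ on this point and on $[Z]$, modulo $q^{k+1}$.
The result vanishes for generic $(\tau,v)$, and therefore at $(\tau_0,v_0)$.
This holds for all $k$ and $\Psi$.
Since the generic fiber at $(\tau_0,v_0)$ is a primitively polarized point of
$\MC{H}$, the pair lies on the graph itself.
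\end{proof}

\begin{cor}\label{CORfunctions}
Let $I$ be a rational function on $\MC{F}_g$, for instance a quotient of two
projective invariants of the same degree.
Let $(\tau,v)$ be admissible, and assume that $I$ is defined at $(X,L)$.
Then $I(X,L)\in\C((q))$ is the Laurent expansion of the automorphic function
$I([Z(\tau,v,\sigma)])$, which is meromorphic on the disc
\[
|q|<\exp\bigl(-\pi Q(\OP{Im}v)/\OP{Im}\tau\bigr).
\]
\end{cor}
\begin{proof}
The punctured disc is the set of $q=\e(\sigma)$ for which $Z$ lies in the period
domain. Now apply Theorem~\ref{THMmain}.
\end{proof}

\begin{rem}
Let $Z(\tau,v,\sigma_0)$ be the period of any polarized $K3$ surface of Picard
number one. Then $(\tau,v)$ is admissible, and $X$ has geometric Picard number
one. By Saint-Donat \cite{SD}, the series $F_0,\ldots,F_g$ embed $X$ in $\P^g$,
and its equations are the polynomial relations among them.
These are found by linear algebra, to any order in $q$.
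No assumption on the size of $\e(\sigma_0)$ is needed to evaluate an invariant
which is regular at this period point.
By the theorem of de Montessus de Ballore, its value is the limit of a suitable
row of Pad\'e approximants of the series in Corollary~\ref{CORfunctions}.
\end{rem}

We close with the case of quartic surfaces, which is the one raised in
\cite{Ha}. For a smooth quartic form $\Phi$, let $\omega_\Phi$ be its
Poincar\'e residue $2$-form.
An $\OP{SL}(4)$-invariant $I$ of degree $k$ depends only on the polarized
surface and on $\omega_\Phi$.
As a function of the period vector of $\omega_\Phi$, it is a meromorphic
automorphic form $\tilde I$ of weight $k$ in $19$ variables (see \cite{Lo}).

\begin{cor}
Let $g=3$ and let $(\tau,v)$ be generic.
Let $\Phi$ be the quartic relation satisfied by $F=(F_0,F_1,F_2,F_3)$,
normalized by
\[
\sum_rc_r\frac{\partial\Phi}{\partial x_r}(F)
=2\pi i\det\Bigl(c,\ F,\ \frac{\partial F}{\partial z},\
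u\frac{\partial F}{\partial u}\Bigr)\qquad(c\in\C^4).
\]
For every invariant $I$ of even degree, $I(\Phi)$ is the Fourier--Jacobi
expansion of $\tilde I(Z(\tau,v,\sigma))$.
\end{cor}
\begin{proof}
The normalization says that $\omega_\Phi=\pm\omega$.
By Theorem~\ref{THMmain}, the period vector of this form is $\pm Z$.
The sign does not affect a form of even weight.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar} M.~Artin, On the solutions of analytic equations,
Invent. Math. 5 (1968).
\bibitem{AMRT} A.~Ash, D.~Mumford, M.~Rapoport and Y.-S.~Tai,
\emph{Smooth compactifications of locally symmetric varieties}, 2nd ed.,
Cambridge Univ. Press, 2010.
\bibitem{BFM} R.~Bezrukavnikov, M.~Finkelberg and I.~Mirkovi\'c,
Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices,
Compos. Math. 141 (2005).
\bibitem{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima,
Towards a mathematical definition of Coulomb branches of $3$-dimensional
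$\mathcal{N}=4$ gauge theories, II, Adv. Theor. Math. Phys. 22 (2018).
\bibitem{CLM} C.~Ciliberto, A.~Lopez and R.~Miranda,
Projective degenerations of $K3$ surfaces, Gaussian maps, and Fano threefolds,
Invent. Math. 114 (1993).
\bibitem{CD} A.~Clingher and C.~Doran,
Lattice polarized $K3$ surfaces and Siegel modular forms, arXiv:1004.3503.
\bibitem{CMW} A.~Clingher, A.~Malmendier and B.~Williams,
On the Vinberg family of $K3$ surfaces, arXiv:2606.07849.
\bibitem{De} P.~Deligne,
\emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers},
Lecture Notes in Math. 163, Springer, 1970.
\bibitem{Fr} R.~Friedman,
A new proof of the global Torelli theorem for $K3$ surfaces,
Ann. of Math. 120 (1984).
\bibitem{GHS} V.~Gritsenko, K.~Hulek and G.~Sankaran,
The Kodaira dimension of the moduli of $K3$ surfaces, Invent. Math. 169 (2007).
\bibitem{GHSi} M.~Gross, P.~Hacking and B.~Siebert,
Theta functions on varieties with effective anti-canonical class,
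Mem. Amer. Math. Soc. 278 (2022).
\bibitem{Ha} K.~Hashimoto,
Period map of a certain $K3$ family with an $\MF{S}_5$-action,
with an appendix by T.~Terasoma, J. Reine Angew. Math. 652 (2011).
\bibitem{In} K.~Intriligator,
Compactified little string theories and compact moduli spaces of vacua,
Phys. Rev. D 61 (2000).
\bibitem{KO} N.~Katz and T.~Oda,
On the differentiation of de Rham cohomology classes with respect to parameters,
J. Math. Kyoto Univ. 8 (1968).
\bibitem{KU1} T.~Koike and T.~Uehara,
A gluing construction of $K3$ surfaces, arXiv:1903.01444.
\bibitem{KU2} T.~Koike and T.~Uehara,
A gluing construction of projective $K3$ surfaces,
\'Epijournal G\'eom. Alg\'ebrique 6 (2022).
\bibitem{KS} M.~Kontsevich and Y.~Soibelman,
Affine structures and non-Archimedean analytic spaces,
in \emph{The unity of mathematics}, Progr. Math. 244, Birkh\"auser, 2006.
\bibitem{Lo} E.~Looijenga,
Compactifications defined by arrangements, II, Duke Math. J. 119 (2003).
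\bibitem{MT} K.~Matsumoto and T.~Terasoma,
Thomae type formula for $K3$ surfaces given by double covers of the projective
plane branching along six lines, arXiv:1001.4865.
\bibitem{Na} A.~Nagano,
A theta expression of the Hilbert modular functions for $\sqrt5$ via the periods
of $K3$ surfaces, arXiv:1604.03149.
\bibitem{RS} H.~Ruddat and B.~Siebert,
Period integrals from wall structures via tropical cycles, canonical coordinates
in mirror symmetry and analyticity of toric degenerations,
Publ. Math. IH\'ES 132 (2020).
\bibitem{SD} B.~Saint-Donat,
Projective models of $K3$ surfaces, Amer. J. Math. 96 (1974).
\bibitem{Sa} K.~Sakai,
F-theory on $K3$ surfaces and orthogonal modular forms, arXiv:2609.10669.
\bibitem{We} B.~Webster,
On the geometry of Coulomb branches, arXiv:2607.15177.
\end{thebibliography}

\end{document}
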